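\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{rthm}{Theorem}
\renewcommand{\therthm}{\Alph{rthm}}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Kbar}{\bar K}
\newcommand{\sT}{\mathcal T}
\newcommand{\sP}{\mathcal P}
\newcommand{\sL}{\mathcal L}
\newcommand{\sM}{\mathcal M}
\newcommand{\sA}{\mathcal A}
\newcommand{\sO}{\mathcal O}
\newcommand{\sS}{\mathcal S}
\newcommand{\fp}{\mathfrak p}
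\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\hh}{\widehat h}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Trop}{Trop}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\rk}{rk}

\title{Lehmer's problem for torus bundles and semiabelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve Lehmer's problem, up to $\varepsilon$ in the exponent, for semiabelian varieties that need not be split. The abelian quotient is assumed to have complex multiplication or infinitely many supersingular places. The optimal exponent depends on the Ribet characters of the point, and we determine it for every point whose image generates the abelian quotient. We deduce this from a Lehmer bound on torus bundles over abelian varieties, such as the Poincar\'e biextension.
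\end{abstract}

\maketitle

\section{Introduction}

Consider a semiabelian variety over a number field $K$, written as an extension
\[
0\longrightarrow \Gm^t\longrightarrow G\overset{\pi}{\longrightarrow} A\longrightarrow 0
\]
of an abelian variety $A$ of dimension $g$. Lehmer's problem asks how small the canonical height of a point of degree $D$ can be. Up to powers of $\log D$, the answer is due to Dobrowolski for $\Gm$ \cite{Dob79}, to Laurent for CM elliptic curves \cite{Lau83}, to Amoroso and David for tori \cite{AD99}, and to David and Hindry for CM abelian varieties \cite{DH00}. Mello has recently treated elliptic curves by working at a supersingular prime \cite{Mel26}. These results all use a lift of Frobenius to characteristic zero.

Two obstacles appear for non-split extensions. First, Frobenius acts by $q$ on the torus and by an endomorphism of size $\sqrt q$ on $A$, and such a pair extends to $G$ only if the extension class is torsion. Second, $G$ may contain the Ribet points of \cite{JR87}. They are unusually divisible, and the toric part of their height vanishes \cite{Ber95,CL99}. Their relevance to problems of Lehmer type was pointed out by Bertrand \cite{Ber95} and R\'emond \cite[\S5]{Rem17}. To our knowledge, no bound with the optimal exponent was known for non-split $G$.

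We follow Hultberg \cite{Hul24} in regarding $G$ as an adelically metrized torus bundle over $A$. The line bundles defining $G$ are algebraically trivial. A torus bundle defined by \emph{symmetric} line bundles is in general not a group, but every lift of Frobenius on the base extends to it. It is then a dynamical torus bundle in the sense of \cite[Section 3]{Hul24}. We solve Lehmer's problem on these bundles, and we turn each small point of $G$ into a small point on one of finitely many of them.

\subsection{Statement of results}

A point \emph{generates} an algebraic group if it lies in no proper algebraic subgroup. For a point $x$ of an abelian variety, $|x|^2$ denotes its N\'eron--Tate height for a fixed symmetric ample line bundle. For a non-zero vector $u$ in a fibre of an adelically metrized line bundle we put
\[
|u|=\sum_v n_v\,\bigl|\log\|u\|_v\bigr| .
\]
Here $v$ runs over the places of a field of definition $K'$ and $n_v=[K'_v:\Q_v]/[K':\Q]$.

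Let $c:\Z^t\to A^\vee(K)$ be the class of $G$, and let $\sP$ be the canonically metrized Poincar\'e bundle on $A\times A^\vee$. A point $P\in G(\Kbar)$ above $x$ is a family of non-zero vectors $u_m\in\sP_{(x,c(m))}$, multiplicative in $m\in\Z^t$. Write $u_1,\dots,u_t$ for the vectors belonging to the standard basis, and set
\[
\hh(P)=|x|^2+\sum_{i=1}^t|u_i|,\qquad \|P\|=|x|+\sum_{i=1}^t|u_i| .
\]
The first function is the canonical height of the compactification with fibre $(\PP^1)^t$. The second is its homogeneous version. It is a norm on $G(\Kbar)\otimes\Q$.

\begin{definition}
Suppose that $x=\pi(P)$ generates $A$. We call $m\in\Z^t$ a \emph{Ribet character} of $P$ if $|u_m|=0$ and $c(m)=\gamma(x)$ in $A^\vee(\Kbar)\otimes\Q$ for some $\gamma\in\Hom(A,A^\vee)\otimes\Q$ with $\gamma^\vee=-\gamma$. The Ribet characters form a saturated subgroup $R(P)$ of $\Z^t$. We put
\[
e(P)=2g+t-\rk R(P).
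\]
\end{definition}

\begin{definition}
An abelian variety over $K$ is \emph{admissible} if it has complex multiplication over $\Kbar$, or if it has supersingular reduction at infinitely many places.
\end{definition}

By Elkies' theorem \cite{Elk89}, all powers of an elliptic curve over $\Q$, or over any number field with a real place, are admissible.

\begin{rthm}\label{thm:main}
Suppose that $A$ is admissible and let $\varepsilon>0$. There is a constant $C(G,\varepsilon)>0$ such that every non-torsion $P\in G(\Kbar)$ whose image generates $A$ satisfies
\[
\|P\|\ \ge\ C(G,\varepsilon)\,[K(P):K]^{-\frac1{e(P)}-\varepsilon}.
\]
\end{rthm}

The exponent is attained along the division points of any such $P$.

\begin{rthm}\label{thm:optimal}
Let $A$ be arbitrary and let $P\in G(\Kbar)$ be a non-torsion point whose image generates $A$. There are an integer $k_0\geq1$ and points $P_k\in G(\Kbar)$, $k\geq 1$, such that $kP_k-k_0P$ is torsion and
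\[
e(P_k)=e(P),\qquad \|P_k\|=k_0\|P\|/k,\qquad [K(P_k):K]\ll_P k^{e(P)}.
\]
\end{rthm}

Theorem \ref{thm:main} gives $\hh(P)\gg[K(P):K]^{-2/e(P)-\varepsilon}$. By analogy with tori and abelian varieties one might expect the exponent $1/\dim G$ away from Ribet points. This is false. Example \ref{eg} gives a semiabelian surface without Ribet characters on which the exponent $2/3$ is optimal.

We now describe the result on torus bundles. Let $\sL_1,\dots,\sL_t$ be symmetric rigidified line bundles on $A$, with their canonical metrics. Let $\sT$ be the associated torus bundle. Its points are the tuples $P=(x,u_1,\dots,u_t)$ with $u_i\in(\sL_i)_x$ non-zero, and $\hh(P)$ is defined by the formula above. Put $\sL^m=\bigotimes\sL_i^{m_i}$ and $u_m=\bigotimes u_i^{m_i}$. We call $P$ \emph{non-degenerate} if $x$ generates $A$ and if $|u_m|\neq0$ for all $m\ne0$ such that $\sL^m$ is numerically trivial. Let $\omega(P)$ be the least degree of a form over $K$ that vanishes at $P$ but not on $\sT$, for the projective embedding fixed in Section \ref{sec:dil}.

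\begin{rthm}\label{thm:bundle}
Suppose that $A$ is admissible and $n=\dim\sT\geq1$, and let $\varepsilon>0$. All non-degenerate $P\in\sT(\Kbar)$ satisfy
\[
\hh(P)\gg_{\sT,\varepsilon}\omega(P)^{-1-\varepsilon}\qquad\text{and}\qquad \hh(P)\gg_{\sT,\varepsilon}[K(P):K]^{-\frac1n-\varepsilon}.
\]
\end{rthm}

\begin{remark}
Removing $\varepsilon$ would settle Lehmer's original question. For tori and CM abelian varieties, \cite{AD99,DH00} lose only logarithmic factors, which is sharper than our bound. Our concern is the case where the bundle is non-trivial.
\end{remark}

Several tools are borrowed. The use of Hilbert functions in place of a zero estimate is due to Amoroso and Viada \cite{AV12}. Small sections built from iterates are taken from Looper \cite{Loo24}. Choosing a prime at which few conjugates collide goes back to \cite{Dob79}. Dividing the extension class to make it small is an idea of K\"uhne \cite{Kuh22}. To these we add a length estimate for ideals defined by Witt vectors, a convexity property of degrees under iteration, and the passage from $G$ to a torus bundle built from a whole N\'eron--Severi group.

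\subsection{Organization of the article}

Section \ref{sec:prelim} collects known facts on heights, Hilbert functions and lifts of Frobenius. Section \ref{sec:bundles} studies endomorphisms of torus bundles and their effect on subvarieties. In Section \ref{sec:congruences} we show that the Frobenius images of a small point impose few conditions on forms. Theorem \ref{thm:bundle} is proved in Section \ref{sec:proof}, and Theorems \ref{thm:main} and \ref{thm:optimal} in Section \ref{sec:semiabelian}.

\section{Preliminaries}\label{sec:prelim}

It suffices to prove the theorems after a finite extension of $K$. We therefore assume that all homomorphisms between the abelian varieties under consideration are defined over $K$.

\subsection{Canonical metrics}

A rigidified line bundle on an abelian variety that is symmetric or algebraically trivial has a canonical adelic metric, see \cite{CL99}. These metrics are compatible with tensor products, with pullback along homomorphisms and with rigidified isomorphisms. In particular, the biextension isomorphisms
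\[
\sP_{(x+x',y)}\cong\sP_{(x,y)}\otimes\sP_{(x',y)},\qquad \sP_{(x,y+y')}\cong\sP_{(x,y)}\otimes\sP_{(x,y')}
\]
are isometries, defined over the field of the points involved. The first one is the group law of $G$. We have $|u\otimes u'|\le|u|+|u'|$ and $|u^k|=|k|\,|u|$. For $u\in\Kbar^\times$, the number $|u|$ is twice the Weil height.

\begin{lemma}\label{lem:vector}
Let $\sL$ be a symmetric rigidified line bundle on an abelian variety $B$ over $K$. For $z\in B(\Kbar)$ and an integer $R\ge1$, there is a non-zero $\xi\in\sL_z$ of degree at most $R^2$ over $K(z)$ with $|\xi|\ll_{\sL}|z|^2+R^{-2}$.
\end{lemma}

\begin{proof}
Suppose that $\sL$ is very ample. Some member $s$ of a fixed basis of sections does not vanish at $Rz$. The numbers $\log\|s(Rz)\|_v$ are bounded above by constants, almost all zero, and their weighted sum is $-\hh_\sL(Rz)$. Hence $|s(Rz)|\ll1+R^2|z|^2$. A general $\sL$ is a difference of two symmetric very ample bundles, so $\sL_{Rz}$ again contains a non-zero $K(z)$-rational vector satisfying this bound. Since $\sL_{Rz}\cong\sL_z^{R^2}$, we may take an $R^2$-th root.
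\end{proof}

\begin{theorem}[Masser \cite{Mas84}]\label{thm:masser}
For an abelian variety $B$ over $K$ there is $\lambda>0$ with the following property. A point $y$ of degree at most $D$ over $K$ either satisfies $|y|\gg D^{-\lambda}$ or is torsion of order $\ll D^\lambda$.
\end{theorem}

\subsection{Hilbert functions}

For a reduced closed subscheme $V\subset\PP^N_K$, let $H(V;L)$ be the dimension of the degree $L$ part of its homogeneous coordinate ring. It is non-decreasing in $L$. We say that $V$ is \emph{isolated in degree} $\delta$ if its components are components of the zero set of a family of forms of degree $\delta$. In that case $\deg V\le\delta^N$ by B\'ezout's inequality.

\begin{theorem}[Chardin \cite{Cha89}, Chardin--Philippon {\cite[Corollaire 3]{CP99}}]\label{thm:hilbert}
If $V$ has pure dimension $d$, then $H(V;L)\le\binom{L+d}{d}\deg V$. If moreover $V$ is a union of $J$ subvarieties of pure dimension $d$, each isolated in degree $\delta$, then
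\[
H(V;L)\ \ge\ \binom{L-JN\delta+d}{d}\deg V\qquad\text{for }L>JN\delta.
\]
\end{theorem}

The lower bound is recalled in a slightly sharper form in \cite[Theorem 2.7]{GM17}.

\subsection{Frobenius places}

\begin{definition}
A \emph{Frobenius place} of $A$ is a triple $(\fp,q,\varphi)$ of the following kind. The place $\fp$ of $K$ is unramified over a prime $p$, and $A$ has good reduction at $\fp$. The integer $q=p^f$ is a power of the residue cardinality. The endomorphism $\varphi\in\End(A)$ reduces to the $q$-Frobenius and is diagonal in some $\Z_p$-basis of $T_pA$.
\end{definition}

Reduction is injective on endomorphisms, so $\varphi$ is central in $\End(A)$.

\begin{lemma}\label{lem:places}
If $A$ is admissible, there is $f_0$ such that infinitely many primes $p$ lie below a Frobenius place with $f\le f_0$.
\end{lemma}

\begin{proof}
Suppose that $E\subset\End(A)\otimes\Q$ is commutative and semisimple of degree $2g$. Let $\iota$ be the index of $E\cap\End(A)$ in the maximal order $\sO_E$. Take a large prime $p$ that splits completely in $E$, and any $\fp\mid p$. The Frobenius endomorphism of the reduction commutes with $E$ and so lies in $\sO_E$, see \cite{ST68}. Its $\iota$-th multiple lifts to an endomorphism of $A$. This lift kills $A[\iota]$ because $p\nmid\iota$, so Frobenius itself lifts. It is diagonalizable because $T_pA$ is a module over $\sO_E\otimes\Z_p\cong\Z_p^{2g}$.

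At a supersingular place of residue cardinality $q_0$, Frobenius is semisimple. Its eigenvalues are $\sqrt{q_0}$ times roots of unity whose order is bounded in terms of $g$. Hence a bounded power of Frobenius is multiplication by an integer.
\end{proof}

\section{Torus bundles}\label{sec:bundles}

\subsection{Dilations}\label{sec:dil}

We compactify $\sT$ by the toric bundle $\pi:X\to A$ of lines in $\sO\oplus\sL_1\oplus\dots\oplus\sL_t$. Choose a symmetric ample rigidified $\sM$ on $A$ such that $\mathcal H=\sO(1)\otimes\pi^*\sM$ is ample. A suitable power $\mathcal H^{a_0}$ defines a projectively normal embedding $X\subset\PP^N$, which we fix. The function
\[
h_X(P)=a_0\Bigl(\hh_\sM(x)+\sum_v n_v\log\max\{1,\|u_1\|_v,\dots,\|u_t\|_v\}\Bigr)
\]
differs from the Weil height of this embedding by a bounded function, and $h_X\ll\hh$. The degree of a subvariety of $\sT$ means the degree of its closure.

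Let $\varphi\in\End(A)$ be central and let $q\geq1$. Suppose that $\varphi^*\sL\cong\sL^q$ for $\sL=\sM,\sL_1,\dots,\sL_t$. The unique rigidified isomorphisms define
\[
\Phi:X\to X,\qquad (x,[u_0:\dots:u_t])\mapsto(\varphi(x),[u_0^q:\dots:u_t^q]).
\]
We call $\Phi$ a \emph{dilation of weight} $q$. It satisfies $\Phi^*\mathcal H\cong\mathcal H^q$ and $h_X\circ\Phi=q\,h_X$. It is finite of degree $q^n$ and restricts to a finite \'etale map $\sT\to\sT$. Dilations commute with each other and preserve non-degeneracy.

\begin{lemma}\label{lem:lift}
If $p$ is large, a Frobenius place $(\fp,q,\varphi)$ defines a dilation $\Phi$ of weight $q$. It is given on $X$ by a tuple $F=(F_0,\dots,F_N)$ of $\fp$-integral forms of degree $q$ over $K$, without common zero on $X$, such that $F_i\equiv x_i^q \pmod \fp$.
\end{lemma}

\begin{proof}
Let $\sL$ be one of $\sM,\sL_1,\dots,\sL_t$. The bundle $\varphi^*\sL\otimes\sL^{-q}$ has trivial reduction, so it is numerically trivial. Being symmetric, it is a $2$-torsion point of $A^\vee$. Reduction is injective on $2$-torsion, so this bundle is trivial.

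The rigidified isomorphism $\varphi^*\sL\cong\sL^q$ extends over the local ring of $\fp$. By uniqueness, it reduces to the canonical isomorphism between the Frobenius pullback and the $q$-th power. Thus $\Phi$ extends to the natural model of $X$ and reduces to the $q$-Frobenius. After scaling by a unit, the sections $\Phi^*x_i-x_i^q$ are divisible by $p$. For large $p$, every section of every $\sO_{\PP^N}(k)$ on this model is the restriction of a $\fp$-integral form. The claim follows.
\end{proof}

\subsection{Preperiodic subvarieties}

The following lemma is standard.

\begin{lemma}\label{lem:split}
Let $(S,\varphi)$ be a torus with its $q$-th power map, or $A$ with the endomorphism underlying a dilation of weight $q$. Suppose $q>1$. Then every closed $Y\subset S$ with $\varphi(Y)=Y$ is a finite union of torsion cosets.
\end{lemma}

\begin{proof}
After passing to $\Kbar$ and to a power of $\varphi$, we may assume that $Y$ is irreducible, say of dimension $d$. Every connected algebraic subgroup $B$ is stable under $\varphi$, and $\varphi|_B$ has degree $q^{\dim B}$. Let $B$ be the identity component of the stabilizer of $Y$. The degree of $\varphi^k|_Y$ is $q^{kd}$. It is also the number of points of $\ker\varphi^k$ that stabilize $Y$, which is $\ll q^{k\dim B}$. Hence $Y=y+B$, and $(\varphi-1)y\in B$. Since $\varphi-1$ is an isogeny of both $S$ and $B$, we can choose $y$ to be torsion.
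\end{proof}

\begin{proposition}\label{prop:wander}
Let $\Phi$ be a dilation of weight $q>1$. Let $V\subsetneq\sT$ be closed and $K$-irreducible, and suppose that $V$ contains a non-degenerate point. Then the subvarieties $\Phi^k(V)$, $k\ge0$, are pairwise distinct.
\end{proposition}

\begin{proof}
Otherwise, we replace $V$ by an image and $\Phi$ by a power to get $\Phi(V)=V$. We show that all points of $V$ are then degenerate. If $V$ does not dominate $A$, this follows from Lemma \ref{lem:split} applied to the closure of $\pi(V)$. So assume that it does. After forgetting some of the coordinates $u_i$, we may assume that $V$ is a hypersurface. Its generic fibre has an equation $\sum_{m\in I}f_mu_m=0$, where $I\subset\Z^t$ is finite with at least two elements and $f_m$ is a non-zero rational section of $\sL^{-m}$.

Let $E$ be a prime divisor on $A$, and trivialize the $\sL_i$ at its generic point. Let $\Trop_E\subset\R^t$ be the set of vectors $(w(u_1),\dots,w(u_t))$, where $w$ runs over the real valuations of $K(V)$ extending $\ord_E$. By Kapranov's theorem, see \cite{Gub13}, it is the set of $\xi$ for which
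\begin{equation}\label{eq:trop}
\min_{m\in I}\bigl(\ord_Ef_m+\langle m,\xi\rangle\bigr)
\end{equation}
is attained at least twice. Let $\Sigma$ be the closed cone on which $\min_{m\in I}\langle m,\xi\rangle$ is attained at least twice. Each $\Trop_E$ lies within bounded distance of $\Sigma$, and almost all of them equal $\Sigma$.

Since $\varphi$ is \'etale, $w\mapsto w\circ\Phi^*$ maps the set of all the valuations above onto itself. It multiplies the associated vector by $q$. So $\bigcup_E\Trop_E$ is stable under multiplication by $q$, and therefore it is contained in $\Sigma$.

Let $m_0$ be a vertex of the convex hull of $I$. On its open normal cone, the minimum \eqref{eq:trop} is attained only once. By connectedness it is always attained at $m_0$. Letting $\xi\to0$ gives $\ord_Ef_m\ge\ord_Ef_{m_0}$ for all $E$ and $m$. Thus $f_m/f_{m_0}$ is a regular section of $\sL^{m_0-m}$, and it vanishes nowhere if $m$ is also a vertex. It follows that $\sL^{m_0-m}$ is torsion for every $m\in I$. Having a non-zero section, it is trivial, and $f_m/f_{m_0}$ is constant.

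Let $\Lambda$ be the lattice generated by $I-m_0$. The functions $u_m$, $m\in\Lambda$, define a morphism $\chi:\sT\to\Hom(\Lambda,\Gm)$ with $\chi\circ\Phi=\chi^q$. The closure of $\chi(V)$ is a proper subvariety, and it is mapped onto itself by the $q$-th power map. By Lemma \ref{lem:split}, at each point of $V$ some $u_m$ with $0\ne m\in\Lambda$ is a root of unity.
\end{proof}

\subsection{Degrees of images}

Let $V\subset\sT$ be closed and $K$-irreducible of dimension $d$, with generic point $y$. For a dilation $\Phi$ of weight $q$, the projection formula gives
\begin{equation}\label{eq:deg}
\rho_V(\Phi):=\frac{\deg V}{\deg\Phi(V)}=q^{-d}\,[K(y):K(\Phi y)].
\end{equation}
We need to control how much and for how long the degree can drop under iteration.

\begin{lemma}\label{lem:coprime}
If $\Phi_1,\dots,\Phi_s$ have pairwise coprime weights, then $\prod_i\rho_V(\Phi_i)\le\deg V$.
\end{lemma}

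\begin{proof}
If $\Phi$ and $\Phi'$ have coprime weights, then $(\Phi,\Phi'):\sT\to\sT^2$ is injective on geometric points. Hence $K(y)=K(\Phi y,\Phi'y)$. The field $K(\Phi\Phi'y)$ lies in both $K(\Phi y)$ and $K(\Phi'y)$, so
\[
[K(y):K(\Phi y)]\le[K(\Phi'y):K(\Phi\Phi'y)].
\]
Thus $\rho_V(\Phi)\rho_V(\Phi')\le\rho_V(\Phi\Phi')$. We conclude by induction, as $\rho_V\le\deg V$.
\end{proof}

The next proof uses the Lazard correspondence \cite{Laz65} in the form of \cite[Theorems A and B]{GK09}. A torsion-free $p$-adic analytic pro-$p$ group of dimension less than $p$ is saturable. Its underlying set is functorially a $\Z_p$-Lie lattice, and its closed subgroups are Lie sublattices. The two structures have the same Haar measure, because a saturable group has a basis of open subgroups whose cosets are also additive cosets. Hence indices are preserved.

\begin{proposition}\label{prop:convex}
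Let $\Phi$ come from a Frobenius place with $p$ large. There is a constant $C$, depending only on $\Phi$, with the following property. For every $V$ and every $l\geq0$ there is $k_0\in\{0,\dots,l\}$ such that
\[
p^{k_0}\le C\rho_V(\Phi^{k_0}),\qquad \deg\Phi^k(V)\le C\deg\Phi^{k'}(V)\quad\text{for }k_0\le k\le k'\le l.
\]
\end{proposition}

\begin{proof}
We construct a convex function $\psi:\{0,\dots,l\}\to\Z$ with
\begin{equation}\label{eq:psi}
\log_p\deg\Phi^k(V)=\log_p\deg\Phi^l(V)+\psi(k)+O(1),
\end{equation}
where the error depends only on $\Phi$. Let $k_0$ be the first point at which $\psi$ is minimal. Then $\psi(0)-\psi(k_0)\ge k_0$, and $\psi$ is non-decreasing after $k_0$. This gives both assertions.

The point $o=(0,1,\dots,1)\in\sT(K)$ is fixed by all dilations. The group $\pi_1(\sT(\C),o)$ is a central extension of $H_1(A(\C),\Z)$ by $\Z^t$. Its pro-$p$ completion $\Gamma$ is a central extension of $T_pA$ by $\Z_p^t$. Let $\mathfrak n$ be the Lie lattice of $\Gamma$. The dilation of weight $1$ above $[-1]$ splits $\mathfrak n$ into the eigenspaces $T_pA\oplus\Z_p^t$. On this sum $\Phi$ acts as $\varphi\oplus q$, so it is diagonal in a basis of $\mathfrak n$.

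Let $U$ be the image of $\mathrm{Gal}(\Kbar/K)$ in $\mathrm{GL}(\mathfrak n)$. It commutes with $\Phi$. Put $\Pi_j=\Phi^j(\Gamma)\rtimes U$. The group $\Pi_0$ is a quotient of the \'etale fundamental group of $\sT$. The cover $\Phi^j$ has $p$-power degree and $\pi_1(\sT(\C),o)$ is nilpotent, so this cover corresponds to the $\Pi_0$-set $\Pi_0/\Pi_j$.

Let $\mathcal G\subset\Pi_0$ be the image of the absolute Galois group of $K(\Phi^ly)$. We choose it within its conjugacy class so that $y$ corresponds to the trivial coset in $\Pi_0/\Pi_l$. Then $\Phi^ky$ corresponds to the trivial coset in $\Pi_0/\Pi_{l-k}$, and
\[
[K(\Phi^ky):K(\Phi^ly)]=[\mathcal G:\mathcal G\cap\Pi_{l-k}].
\]

Let $U'$ be the kernel of $U\to\mathrm{GL}(\mathfrak n/p\mathfrak n)$. Intersecting all groups with $\Gamma\rtimes U'$ changes this index by a factor of at most $[U:U']$. The group $\Gamma\rtimes U'$ is torsion-free, analytic and pro-$p$. Its dimension is at most $(2g+t)+(2g+t)^2<p$. Let $\mathfrak u$ and $\mathfrak g$ be the Lie lattices of $U'$ and $\mathcal G\cap(\Gamma\rtimes U')$. The Lie lattice of $\Phi^j(\Gamma)\rtimes U'$ is $\mathfrak h_j=\Phi^j\mathfrak n\oplus\mathfrak u$. We have
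\[
\log_p[\mathfrak g:\mathfrak g\cap\mathfrak h_j]=\log_p[\mathfrak h_0:\mathfrak h_j]-\log_p[\mathfrak h_0:\mathfrak g+\mathfrak h_j].
\]
The first term on the right is linear in $j$. To compute the second, form a matrix from generators of $\mathfrak g$, a basis of $\mathfrak u$, and the images under $\Phi^j$ of an eigenbasis of $\mathfrak n$. Then $\log_p[\mathfrak h_0:\mathfrak g+\mathfrak h_j]$ is the least valuation of a maximal minor. This is a minimum of affine functions of $j$. So the left side is convex in $j$, and \eqref{eq:deg} gives \eqref{eq:psi} with
\[
\psi(k)=(k-l)fd+\log_p[\mathfrak g:\mathfrak g\cap\mathfrak h_{l-k}].\qedhere
\]
\end{proof}

\section{Frobenius congruences}\label{sec:congruences}

Fix $\fp$, $q$, $\Phi$ and $F$ as in Lemma \ref{lem:lift}. The constants in this section may depend on them. Let $Z\subset\sT(\Kbar)$ be a finite non-empty Galois-stable set, and put $Z_k=\Phi^k(Z)$.

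\subsection{An ideal of small colength}

Fix an embedding $\Kbar\to\C_p$ inducing $\fp$, and let $v$ be the valuation with $v(p)=1$. Coordinates of a point of $\PP^N(\C_p)$ are \emph{normalized} if their least valuation is $0$. The map $F$ preserves normalized coordinates. Let $\mathfrak o\subset\C_p$ be the unramified extension of $\Z_p$ with residue field $\mathbb F_q$, and put $\sA=\mathfrak o[x_0,\dots,x_N]$. Lengths are taken over $\mathfrak o$.

We use the ramified Witt vectors $W=W_{\mathfrak o}$ for the uniformizer $p$, see \cite[\S1.2]{FF18}. The $\mathfrak o$-algebra endomorphism $f\mapsto f\circ F$ of $\sA$ is congruent to $f\mapsto f^q$ modulo $p$. By Dwork's lemma there is an $\mathfrak o$-algebra homomorphism $\sA\to W(\sA)$, $f\mapsto(w_l(f))_{l\ge0}$, such that
\begin{equation}\label{eq:ghost}
f\circ F^k=\sum_{l=0}^kp^l\,w_l(f)^{q^{k-l}}\qquad\text{for all }k\ge0.
\end{equation}

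\begin{proposition}\label{prop:witt}
Let $M\ge2$ be an integer. Put $j=\lceil\log_2M\rceil$, $k_1=M+j\lceil4M\log M\rceil$ and $k_2=k_1+j$. There is a homogeneous ideal $\fc\subset\sA$ with the following properties.
\begin{enumerate}
\item If $f\in\fc$ is a form and $z$ is a normalized coordinate vector of a point of $Z_k$ with $k\ge k_2$, then $v(f(z))\ge M$.
\item For all $L\geq 0$, the length of $\sA_L/\fc_L$ is at most $2M\max_{k\le k_2}H(Z_k;L)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix normalized coordinates $z$ for the points of $Z$. For $k\ge M$ and $0\le i\le M$, consider the condition
\begin{equation}\label{eq:cond}
v(w_l(f)(z))\ge q^{l-k}\qquad\text{for all }l<i\text{ and all }z .
\end{equation}
Take $a\in\C_p$ with $v(a)=q^{-k}$. Condition \eqref{eq:cond} says that each Witt vector $(w_l(f)(z))_{l<i}$ is a multiple of the Teichm\"uller element $[a]$. It therefore defines an ideal of $\sA$. Let $\fc_{k,i}$ be the homogeneous ideal spanned by the forms satisfying it. These ideals increase with $k$ and decrease with $i$, and $\fc_{k,0}=\sA$. They contain $p^M$, because the first $M$ components of $p^M$ vanish in $W(\mathbb F_q)$. We set $\fc=\fc_{k_1,M}$.

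Let $f\in\fc_{k,i}$ and $k'\ge k+j$. In the expansion \eqref{eq:ghost} of $f(F^{k'}z)$, the terms with $l<i$ have valuation at least $q^j\ge M$. For $i=M$ this proves (1). For $i<M$ it gives
\begin{equation}\label{eq:lead}
f(F^{k'}z)\equiv p^i\,w_i(f)(z)^{q^{k'-i}}\pmod{p^{i+1}}.
\end{equation}

We now work in a fixed degree $L$. Put $H=\max_{k\le k_2}H(Z_k;L)$. Let $\lambda_{k,i}$ be the colength of $\fc_{k,i}$ in degree $L$, and put $S_k=\sum_{i=1}^M\lambda_{k,i}$. Then $\lambda_{k,M}\le S_k\le M\lambda_{k,M}$. Since $Z_k$ is defined over $K$, the forms vanishing on it are a saturated submodule of $\sA_L$ of corank $H(Z_k;L)$. By \eqref{eq:ghost}, a form vanishing on $Z_0,\dots,Z_{M-1}$ lies in $\fc_{M,M}$. Hence $\lambda_{M,M}\le M^2H$ and $S_M\le M^3H$.

Let $M\le k\le k_1$. Let $\fd\subset\sA_L$ be generated by $p^M\sA_L$ and the forms vanishing on $Z_{k+j}$. Its colength is at most $MH$. By \eqref{eq:lead} with $k'=k+j$,
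\[
\fd\cap\fc_{k,i}\subset\fc_{k+j,i+1}\qquad\text{for }i<M.
\]
So $(\fd\cap\fc_{k,i})/(\fd\cap\fc_{k,i+1})$ embeds in the degree $L$ part of $\fc_{k+j,i+1}/\fc_{k,i+1}$. Summing over $i$ yields
\begin{equation}\label{eq:rec}
\lambda_{k,M}\le MH+S_k-S_{k+j}.
\end{equation}

Suppose that $\lambda_{k_1,M}>2MH$. Then $\lambda_{k,M}>2MH$ for all $k\in[M,k_1]$, and \eqref{eq:rec} gives $S_k-S_{k+j}\ge\lambda_{k,M}/2\ge S_k/(2M)$. Therefore
\[
2MH<S_{k_1}\le\Bigl(1-\frac1{2M}\Bigr)^{\lceil4M\log M\rceil}M^3H\le MH.
\]
This contradiction proves (2).
\end{proof}

\begin{lemma}\label{lem:power}
Let $\fc\subset\sA$ be a homogeneous ideal of colength at most $\lambda$ in each degree $\le L$. For $T\geq1$, the colength of $\fc^T$ in degree $L$ is at most $(N+1)T^{N+1}\lambda$.
\end{lemma}

\begin{proof}
The leading term of a non-zero form $f$ is the pair $(a,\alpha)$, where $p^a$ exactly divides $f$ and $x^\alpha$ is the lexicographically largest monomial of $p^{-a}f$ modulo $p$. Leading terms add under multiplication. The colength of a homogeneous ideal in degree $L$ counts the pairs with $|\alpha|=L$ that are not leading terms of its elements.

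If $(a,\alpha)$ is not a leading term for $\fc^T$, then $(\lfloor a/T\rfloor,\lfloor\alpha/T\rfloor)$ is not one for $\fc$. The degree of $\lfloor\alpha/T\rfloor$ takes at most $N+1$ values, all at most $L$. Each pair arises from at most $T^{N+1}$ pairs $(a,\alpha)$ with $|\alpha|=L$.
\end{proof}

\subsection{The determinant}

\begin{proposition}\label{prop:det}
There is an integer-valued function $k(L)=o(\log L)$ with the following property. Let $L$ be large and put $J=\lceil(\log L)^{1/2}\rceil$. If $L\,q^{k(L)+J}\,h_X\le1$ on $Z$, then
\[
H\Bigl(\bigcup_{k(L)\le k<k(L)+J}Z_k\,;L\Bigr)\ \ll\ (\log L)^{2/5}\max_{k\le k(L)}H(Z_k;L).
\]
The function $k(L)$ and the constants do not depend on $Z$.
\end{proposition}

\begin{proof}
We first construct small forms, as in \cite{Loo24}. For each place $v$, put $g_v(z)=\lim_k q^{-k}\log\|F^kz\|_v$ on the affine cone over $X$, using the maximum norm. Then $g_v\circ F=q\,g_v$, and $|g_v-\log\|\cdot\|_v|\le c_v$ for constants $c_v$ that vanish above almost all places of $K$. We may take $c_v=0$ for $v\mid\fp$. By uniqueness of canonical heights, $\sum_vn_vg_v=h_X$.

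The coordinate ring $R$ of $X$ is a finite module over $F^*R$. So it is generated over $F^*R$ by the monomials of degree at most some $c_0$. By iteration, $R_L$ is spanned by forms
\[
s=\prod_{0\le i\le\log_qL}b_i\circ F^i,\qquad b_i\text{ monomials},\quad\deg b_i\le c_0,\quad\sum_iq^i\deg b_i=L.
\]
These forms are $\fp$-integral. On the cone over $X$ they satisfy
\begin{equation}\label{eq:small}
\log|s(z)|_v\le L\,g_v(z)+c_0c_v(1+\log_qL).
\end{equation}

Put $\theta=1/(5N)$, $M=\lceil(\log L)^{1-\theta}\rceil$ and $T=\lceil(\log L)^{2\theta}\rceil$. Let $k(L)$ be the number $k_2$ of Proposition \ref{prop:witt}, so that $k(L)\ll M(\log M)^2=o(\log L)$. Let $r$ be the left side of the asserted inequality, and let $H$ be the maximum on its right side. We have $T^N\ll(\log L)^{2/5}$, so it suffices to derive a contradiction from $r\ge4(N+1)T^NH$.

Choose forms $s_1,\dots,s_r$ as above and coordinate vectors $z_1,\dots,z_r$ of points of the union such that $\Delta=\det(s_a(z_b))\ne0$. Let $v\mid\fp$, and take the ideal $\fc$ of Proposition \ref{prop:witt} for a corresponding embedding into $\C_p$. By Lemma \ref{lem:power}, the elements of $\fc^T$ form a sublattice of $\bigoplus_a\mathfrak o s_a$ of colength at most
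\[
2(N+1)T^{N+1}MH\le TMr/2.
\]
They have valuation at least $TM$ at the normalized $z_b$. Computing the determinant in a basis of this sublattice, we find
\[
\log|\Delta|_v\le L\sum_bg_v(z_b)-\tfrac12TMr\log p\qquad\text{for }v\mid\fp.
\]
At the other places we use \eqref{eq:small}. At the archimedean ones there is an extra term $\log r!\le rN\log(L+1)$. Since $Lh_X(z_b)\le1$, the product formula gives $TMr\ll r\log L$. But $TM\ge(\log L)^{1+\theta}$, which is a contradiction for large $L$.
\end{proof}

\section{The Lehmer bound for torus bundles}\label{sec:proof}

\subsection{Overview of proof}

Suppose that $P$ is too small. A pigeonhole argument produces a proper subvariety $V$ that forms of a suitable degree cannot distinguish from the Galois orbit of an image of $P$. Among several Frobenius places we then select one for which the degrees of the $\Phi^k(V)$ soon stop dropping. These subvarieties are distinct, so $J$ of them impose about $J$ times as many conditions as one. This contradicts Proposition \ref{prop:det}.

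\subsection{Choice of parameters}

Write $\omega=\omega(P)$. Since $H(X;L)\gg L^n$, we have $\omega\ll[K(P):K]^{1/n}$. So it suffices to prove the first inequality of Theorem \ref{thm:bundle}.

Put $b=1/\varepsilon+n^2+3n$ and $s=\lceil2f_0Nb\rceil$, with $f_0$ from Lemma \ref{lem:places}. Choose $s$ Frobenius places with $f\leq f_0$ above distinct large primes $p_1,\dots,p_s$. Let $\Phi_i$ be their dilations, of weights $q_i$. From now on, constants depend only on $\sT$, $\varepsilon$ and these places. For a sufficiently large integer constant $Q_0$, set
\[
Q=Q_0\lceil\omega^\varepsilon\rceil,\qquad \delta_j=\omega\,Q^{\,n^2+3(n-j)}\quad(0\le j\le n),\qquad\sS=\{\Phi_i^k: 1\le i\le s,\ k\geq0,\ q_i^k\le Q\}.
\]
Note that $\delta_0\le Q^b$. We will show that $h_X(P)>1/\delta_0$. This gives $\hh(P)\gg\omega^{-1-(n^2+3n)\varepsilon}$, which proves the theorem since $\varepsilon$ is arbitrary. Assume to the contrary that $h_X(P)\le1/\delta_0$.

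\subsection{The subvariety}

Let $0\le j\le n$ and let $\Psi$ be a product of $j$ elements of $\sS$. Denote by $Z_\Psi$ the Galois orbit of $\Psi(P)$. Let $Y_{j,\Psi}$ be the zero set of the forms of degree $\delta_j$ over $K$ that vanish on $Z_\Psi$. It is contained in $X$ if $Q_0$ is large.

We claim that $Y_{j,\Psi}\neq X$. Let $q\le Q^n$ be the weight of $\Psi$, and let $f$ be a form of degree $\omega$ vanishing at $P$ but not on $X$. The norm of $f^q$ along $\Psi$ is a non-zero section of degree $\omega q^n\le\delta_j$, and it vanishes on $Z_\Psi$. This proves the claim.

Let $d_j$ be the largest dimension of a $K$-irreducible component of $Y_{j,\Psi}$ containing $Z_\Psi$, as $\Psi$ varies. Let $V$ be any component of $Y_{j,\Psi}$ containing $Z_\Psi$, and let $\Phi\in\sS$. Pulling back forms along $\Phi$ shows the following.
\begin{equation}\label{eq:same}
\text{A form of degree}\le\delta_j/Q\text{ vanishes on }\Phi(Z_\Psi)\text{ if and only if it vanishes on }\Phi(V).
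\end{equation}
In particular $\Phi(V)\subset Y_{j+1,\Phi\Psi}$ if $j<n$. Hence $0\le d_0\le\dots\le d_n\le n-1$, and $d_j=d_{j+1}$ for some $j<n$.

Fix such a $j$, and fix $\Psi$ and $V$ with $\dim V=d_j=:d$. Then $V$ is a proper subvariety of $X$ containing the non-degenerate point $\Psi(P)$, and $\deg V\le\delta_j^N\le Q^{Nb}$. For every $\Phi\in\sS$, the variety $\Phi(V)$ contains $Z_{\Phi\Psi}$ and has dimension $d_{j+1}$. So it is a component of $Y_{j+1,\Phi\Psi}$, and it is isolated in degree $\delta_{j+1}$.

\subsection{The prime and the contradiction}

Let $l_i$ be maximal with $q_i^{l_i}\le Q$. Apply Proposition \ref{prop:convex} to $\Phi_i$, $V\cap\sT$ and $l_i$, and call the resulting integer $\kappa_i$. By Lemma \ref{lem:coprime},
\[
\prod_{i=1}^sp_i^{\kappa_i}\ll\deg V\le Q^{Nb}.
\]
By the choice of $s$, some $i$ satisfies $q_i^{\kappa_i}\ll Q^{1/2}$. We fix this $i$ and drop it from the notation.

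Put $L=\delta_j/Q=Q^2\delta_{j+1}$, so that $Q^2\le L\le Q^b$. Let $k(L)$ and $J$ be as in Proposition \ref{prop:det}. Since $k(L)+J=o(\log Q)$, we have $q^{\kappa+k(L)+J}\le Q$ if $Q_0$ is large. Set
\[
Z=\Phi^\kappa(Z_\Psi),\qquad V_k=\Phi^{\kappa+k}(V),\qquad V'=\bigcup_{k(L)\le k<k(L)+J}V_k.
\]
On $Z$ we have $L\,q^{k(L)+J}h_X\le LQ^{j+1}h_X(P)\le\delta_jQ^j/\delta_0\le1$. So Proposition \ref{prop:det} applies, and by \eqref{eq:same} we may replace each $Z_k$ by $V_k$ in its conclusion. Theorem \ref{thm:hilbert} and Proposition \ref{prop:convex} then give
\[
H(V';L)\ll(\log L)^{2/5}\max_{k\le k(L)}H(V_k;L)\ll(\log L)^{2/5}\,L^d\deg V_{k(L)}.
\]

On the other hand, the $V_k$ are distinct by Proposition \ref{prop:wander}. Those occurring in $V'$ are isolated in degree $\delta_{j+1}$, and $L\ge2JN\delta_{j+1}$ if $Q_0$ is large. The same two results give
\[
H(V';L)\gg L^d\deg V'\gg(\log L)^{1/2}\,L^d\deg V_{k(L)}.
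\]
These bounds are incompatible for large $Q_0$. This proves Theorem \ref{thm:bundle}.\qed

\section{Semiabelian varieties}\label{sec:semiabelian}

Let $P$ be as in Theorem \ref{thm:main}. Write $x=\pi(P)$, $D=[K(P):K]$ and $\eta=\|P\|$. We may assume $\eta\le1$. Let $c_1,\dots,c_t$ be the values of $c$ on the standard basis. Choose $S\subset\{1,\dots,t\}$ with
\[
\#S=t-\rk R(P),\qquad\Z^S\cap R(P)=0.
\]
If $g=0$, the point $(u_s)_{s\in S}$ of $\Gm^S$ is non-degenerate, and Theorem \ref{thm:main} follows from Theorem \ref{thm:bundle}. We assume $g\ge1$ from now on. Implied constants and the exponent $C$ below do not depend on $P$, and $C$ does not depend on $\varepsilon$.

\subsection{A reduced basis}

Fix isogenies $A'\to A$ and $A'\to A^\vee$, where $A'=\prod_jA_j^{a_j}$ and the $A_j$ are geometrically simple and pairwise non-isogenous. Choose preimages $x'$ of $x$ and $c_s'$ of $c_s$ in $A'$. After enlarging $K$, the $c'_s$ are rational. The field $K'=K(P,x')$ has degree $\ll D$ over $K$.

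Consider the finite list of all products of the $A_j$ of dimension at most $(t+1)g$. Its members are admissible. For each of them, choose symmetric rigidified line bundles whose classes form a basis of the geometric N\'eron--Severi group. We may assume that they are defined over $K$. We also fix norms on all groups of homomorphisms that occur.

\begin{lemma}\label{lem:basis}
There are a member $B=\prod_iB_i$ of the list, with simple factors $B_i$, and a point $y=(y_i)\in B(K')$ generating $B$, for which the following holds. There are positive integers $\nu_0\ll1$ and $\nu\ll D^C$, and homomorphisms $\alpha:B\to A$ and $\beta_s:B\to A^\vee$, such that $\alpha(y)=\nu_0x$, $\beta_s(y)=\nu c_s$ and
\[
\prod_i|y_i|^{2\dim B_i}\ll\eta^{2g},\qquad\|\alpha|_{B_i}\|\ll\frac\eta{|y_i|},\qquad\|\beta_s|_{B_i}\|\ll\frac\nu{|y_i|}.
\]
\end{lemma}

\begin{proof}
We treat each $j$ separately. The ring $\sO=\End(A_j)$ is an order in a division algebra, say of rank $\varrho$ over $\Z$. Let $\Lambda^+\subset A_j(K')$ be the $\sO$-module generated by the $A_j$-coordinates of $x'$ and of the $c_s'$. The $a_j$ coordinates of $x'$ are $\sO$-linearly independent, because $x$ generates $A$. Complete them by coordinates of the $c'_s$ to a maximal independent family. Let $\Lambda\subset\Lambda^+$ be the free module it spans. It is a Euclidean lattice for the N\'eron--Tate norm, and $\covol\Lambda\ll\eta^{\varrho a_j}$ by Hadamard's inequality.

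Choose $y_1,y_2,\ldots\in\Lambda$ successively, each of minimal length outside the $\sO\otimes\Q$-span of its predecessors. Put $\Lambda_1=\bigoplus_i\sO y_i$. The successive minima of $\Lambda$ of index greater than $\varrho(i-1)$ are at least $|y_i|$. Minkowski's second theorem and Hadamard's inequality give
\[
\prod_i|y_i|^\varrho\ll\covol\Lambda\le\covol\Lambda_1\ll\prod_i|y_i|^\varrho .
\]
Hence $[\Lambda:\Lambda_1]\ll1$ and $\prod_i|y_i|\ll\eta^{a_j}$. By Cramer's rule, the same inequalities show that $\|b_i\|\,|y_i|\ll|\sum_k b_ky_k|$ for all coefficients $b_k\in\sO$.

By Theorem \ref{thm:masser}, the torsion subgroup of $\Lambda^+$ has order $\ll D^{C}$. By the same theorem and Minkowski's first theorem, $\Lambda^+$ modulo torsion has covolume $\gg D^{-C}$. Since $\covol\Lambda_1\ll1$, we get $[\Lambda^+:\Lambda_1]\ll D^{C}$ after enlarging $C$.

Let $y$ be the tuple of all the $y_i$, for all $j$. It generates the corresponding product $B$. Let $\nu_0$ be the product of the indices $[\Lambda:\Lambda_1]$, and $\nu$ that of the indices $[\Lambda^+:\Lambda_1]$. Expressing the coordinates of $\nu_0x'$ and $\nu c'_s$ in terms of the $y_i$ defines $\alpha$ and $\beta_s$, with the stated bounds.
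\end{proof}

\subsection{Passage to a torus bundle}

We now prove Theorem \ref{thm:main}. We construct a point on a torus bundle over $B$, all of whose coordinates have height $\ll R^{-2}$ for one large integer $R$. The powers of $R$ cancel at the end.

\smallskip\noindent\emph{Step 1: the base point.} By Theorem \ref{thm:masser} we can choose an integer $R\ll D^C$ with $R\eta\ge1$ and $R|y_i|\ge\nu$ for all $i$. Put $n_i=\lceil R|y_i|/\nu\rceil$, and let $\mu\in\End(B)$ be multiplication by $n_i$ on $B_i$. Choose $z\in B(\Kbar)$ with $\nu\mu(z)=y$. Then $z$ generates $B$, and
\[
|z|\ll R^{-1},\qquad[K'(z):K']\le\prod_i(\nu n_i)^{2\dim B_i}\ll R^{2\dim B}\eta^{2g}.
\]
The homomorphisms $\tilde\alpha=\nu\alpha\mu$ and $\tilde\beta_s=\beta_s\mu$ satisfy $\|\tilde\alpha\|\ll R\eta$ and $\|\tilde\beta_s\|\ll R$. We have $\tilde\alpha(z)=\nu_0x$, and $\tau_s=c_s-\tilde\beta_s(z)$ is killed by $\nu$.

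\smallskip\noindent\emph{Step 2: the toric coordinates of $P$.} The line bundle $\mathcal C_s=(\tilde\alpha,\tilde\beta_s)^*\sP$ on $B$ is symmetric. Over $K'(z)$ there are isometries
\[
\sP_{(x,c_s)}^{\nu_0}\cong(\mathcal C_s)_z\otimes\sP_{(\nu\alpha\mu(z),\tau_s)}\cong(\mathcal C_s)_z\otimes\sP_{(\alpha\mu(z),\nu\tau_s)}\cong(\mathcal C_s)_z.
\]
Let $v_s\in(\mathcal C_s)_z$ be the image of $u_s^{\nu_0}$.

Let $\sL_1,\dots,\sL_b$ be the line bundles chosen on $B$. The N\'eron--Severi class of $\mathcal C_s$ is bilinear in $\tilde\alpha$ and $\tilde\beta_s$, and a symmetric numerically trivial bundle is $2$-torsion. Therefore
\[
\mathcal C_s^{2}\cong\bigotimes_{a=1}^b\sL_a^{k_{sa}}\qquad\text{with integers }k_{sa},\quad |k_{sa}|\ll R^2\eta.
\]

\smallskip\noindent\emph{Step 3: auxiliary coordinates.} By Lemma \ref{lem:vector} there are non-zero $\xi_a^\circ\in(\sL_a)_z$ with $|\xi_a^\circ|\ll R^{-2}$. By its proof, their $R^2$-th powers are rational over $K'(z)$. Define $\zeta^\circ_s\in\Kbar^\times$ by $v_s^2=\zeta^\circ_s\bigotimes_a(\xi_a^\circ)^{k_{sa}}$.

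Among the first $b+t$ primes, choose $\ell_1,\dots,\ell_b$ that are linearly independent in $\Kbar^\times\otimes\Q$ modulo the span of the $\zeta_s^\circ$. Put $\xi_a=\ell_a^{1/R^2}\xi^\circ_a$, and define $\zeta_s$ by $v_s^2=\zeta_s\bigotimes_a\xi_a^{k_{sa}}$. Each $\xi_a$ has degree at most $R^2$ over $K'(z)$, and
\[
|\xi_a|\ll R^{-2},\qquad|\zeta_s|\ll\eta.
\]
For $s\in S$, let $w_s$ be a $\lceil R^2\eta\rceil$-th root of $\zeta_s$. Then $|w_s|\ll R^{-2}$.

\smallskip\noindent\emph{Step 4: non-degeneracy.} Let $\sT$ be the torus bundle over $B$ defined by $\sL_1,\dots,\sL_b$ and $\#S$ trivial bundles. It belongs to a finite family that does not depend on $P$. We claim that
\[
P'=\bigl(z,(\xi_a)_a,(w_s)_{s\in S}\bigr)\in\sT(\Kbar)
\]
is non-degenerate. The classes of the $\sL_a$ are independent, so we only need to show that the $\zeta_s$, $s\in S$, are multiplicatively independent.

Suppose that $\prod_s\zeta_s^{m_s}=1$ for some $m\in\Z^S$. By the choice of the $\ell_a$, we have $\sum_sm_sk_{sa}=0$ for all $a$. Thus $\bigotimes_s\mathcal C_s^{2m_s}$ is trivial and $\bigotimes_sv_s^{2m_s}=1$. In particular $|u_m|=0$.

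Put $\tilde\beta=\sum_sm_s\tilde\beta_s$. The bundle $(\tilde\alpha,\tilde\beta)^*\sP$ is numerically trivial, which means that
\[
\tilde\alpha^\vee\tilde\beta+\tilde\beta^\vee\tilde\alpha=0.
\]
As $x$ generates $A$, the map $\tilde\alpha$ is surjective and $\tilde\alpha^\vee$ has finite kernel. So $\tilde\beta$ vanishes on the identity component of $\ker\tilde\alpha$, and $\tilde\beta=\gamma\tilde\alpha$ for some $\gamma\in\Hom(A,A^\vee)\otimes\Q$. The displayed equation gives $\gamma^\vee=-\gamma$. Modulo torsion, $c(m)=\tilde\beta(z)=\nu_0\gamma(x)$. Hence $m\in\Z^S\cap R(P)=0$, which proves the claim.

\smallskip\noindent\emph{Step 5: conclusion.} Let $n=\dim B+b+\#S$ be the dimension of $\sT$, and put $D'=[K(P'):K]$. We have $\hh(P')\ll R^{-2}$ and
\[
D'\ll D\cdot R^{2\dim B}\eta^{2g}\cdot R^{2b}\cdot(R^2\eta)^{\#S}=D\,\eta^{e(P)}R^{2n}.
\]
In particular $D'\ll D^C$. Theorem \ref{thm:bundle} gives $R^{2n}\ll D'^{\,1+n\varepsilon}$. Combining these bounds, we obtain
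\[
1\ll D^{1+Cn\varepsilon}\,\eta^{e(P)}.
\]
Since $\varepsilon$ is arbitrary, this proves Theorem \ref{thm:main}.\qed

\subsection{Optimality}

\begin{proof}[Proof of Theorem \ref{thm:optimal}]
Choose a basis of $\Z^t$ containing a basis of $R(P)$. Choose $k_0\geq1$ such that for each basis vector $m\in R(P)$ we have $k_0c(m)=\gamma_m(x)$, where $\gamma_m\in\Hom(A,A^\vee)$ and $(\mathrm{id},\gamma_m)^*\sP$ is trivial. Take $x_k$ with $kx_k=x$. It has degree at most $k^{2g}$ over $K(P)$. We define $P_k$ above $k_0x_k$ by giving a vector for each basis element $m$.

If $m\in R(P)$, there are isometries over $K(x_k)$
\[
\sP_{(k_0x_k,c(m))}\cong\sP_{(x_k,k\gamma_m(x_k))}\cong\sP_{(x_k,\gamma_m(x_k))}^{k}.
\]
The last line is trivial, and we take the vector $1$. If $m\notin R(P)$, we take a $k$-th root of
\[
u_m^{k_0}\in\sP_{(k_0x,c(m))}\cong\sP^k_{(k_0x_k,c(m))}.
\]
Then $P_k$ has degree at most $k^{e(P)}$ over $K(P)$. Moreover $\|kP_k-k_0P\|=0$, so $kP_k-k_0P$ is torsion. The remaining assertions follow, since $R(P)$ depends only on the line spanned by $P$ in $G(\Kbar)\otimes\Q$.
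\end{proof}

We end with the example announced in the introduction. It uses a point of relative height zero in the sense of \cite{Ber95,CL99}.

\begin{example}\label{eg}
Let $E$ be an elliptic curve over $\Q$ without complex multiplication, and let $x\in E(\Q)$ be non-torsion. Choose an imaginary quadratic field $K$ and a non-torsion point $c\in E(K)=E^\vee(K)$ that is negated by complex conjugation. Let $G$ be the extension of $E$ by $\Gm$ with class $c$. The only $\gamma$ with $\gamma^\vee=-\gamma$ is $0$. So $e(P)=3$ for all $P\in G(\Kbar)$ with non-torsion image in $E$.

The degree of the adelic line $\sP_{(x,c)}$ is the N\'eron--Tate pairing of $x$ and $c$. It vanishes by Galois invariance. At finite places, the norms of non-zero $K$-rational vectors are rational powers of the residue cardinality. Since the class group is finite, a power of this line has a generator of norm $1$ at all finite places. That generator also has norm $1$ at the only infinite place. Taking a root gives $P\in G(\Kbar)$ above $x$ with $|u_1|=0$.

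The points $P_k$ of Theorem \ref{thm:optimal} then satisfy $\hh(P_k)\asymp k^{-2}$ and $[K(P_k):K]\ll k^3$. Hence the bound $\hh\gg D^{-2/3-\varepsilon}$ given by Theorem \ref{thm:main} is optimal on $G$. On the split extension $\Gm\times E$, Theorem \ref{thm:bundle} gives $\hh\gg D^{-1/2-\varepsilon}$ for generating points. The exponent in Lehmer's problem therefore depends on the extension class.
\end{example}

\end{document}
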